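\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\begin{document}
\title{Heights of Deligne--Mostow varieties for constant curvature metrics with conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find a closed formula for the height (the arithmetic self-intersection number) of the moduli space of $n+3$ weighted points on the projective line with its complex hyperbolic cone metric. It holds in every dimension $n$ and for all real weights, and involves derivatives of the Hurwitz zeta function at $0,-1,\dots,-n$. In particular it gives the heights of the non-arithmetic Deligne--Mostow ball quotients, and shows that they have the shape predicted by Maillot and R\"ossler for Shimura varieties. We also evaluate the canonical heights of a family of log Fano structures on $\PP^n$, and the mean log-determinant of the Laplacian on convex polyhedra with given cone angles.

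The proof extends to higher dimensions the method by which Kalvin evaluated the Liouville action on a sphere with three conical singularities.
\end{abstract}

\section{Introduction and main results}
\subsection{Introduction}

The height of a variety with a K\"ahler--Einstein metric is the arithmetic counterpart of its volume, and it is rarely known exactly. For Shimura varieties, conjectures of Kudla and of Maillot and R\"ossler \cite{MR1} express it through logarithmic derivatives of $L$-functions at negative integers. Such formulae have been proved for modular and Shimura curves \cite{Ku,KRY,Y}, and for Hilbert, orthogonal and unitary Shimura varieties \cite{BBK,Ho,BH,Guo}. The proofs use automorphic forms and need an arithmetic lattice.

In dimension one arithmeticity can be dispensed with. Kalvin \cite{K}, following A.~and Al.~Zamolodchikov \cite{ZZ}, computed the Liouville action of every constant curvature metric with three conical singularities of angle less than $2\pi$ on the sphere, and deduced a formula for the determinant of the Laplacian; see \cite{K26} for recent applications. Andreasson and Berman \cite{AB} found the corresponding formula for the canonical height of $\PP^1_\Z$ with three weighted points. As far as we know, no such formula has been found in dimension $n\ge2$, and the height of no non-arithmetic ball quotient of dimension $n\geq2$ has been evaluated.

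We solve this problem for all the complex hyperbolic cone manifolds of Deligne and Mostow \cite{DM} and Thurston \cite{Th}. Their volumes are known \cite{McM,KN}. We express their heights through the weights and the Hurwitz zeta function.

The idea is taken from \cite{K}, and for $n=1$ it is also used in \cite{AB}. One does not evaluate the integral defining the action. Instead one differentiates it in the cone angles, finds that the derivative is concentrated at the singularities, integrates, and fixes the constant in the flat case. In higher dimensions the singular divisors are Deligne--Mostow varieties themselves, so the derivative of a height in dimension $n$ is a sum of heights in dimension $n-1$, as in Schl\"afli's formula. Two new tasks arise. We have to solve this recursive system in closed form, and we have to carry the constant of integration across the walls where the variety changes.

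Maillot and R\"ossler \cite{MR2} proved cases of their conjecture for Dirichlet characters by equivariant Riemann--Roch methods. For rational weights those methods may be expected to give our heights modulo logarithms of primes. We do not use them, and our formula is exact.

Subsection~\ref{main} states the results. In Section~\ref{gov} we derive the governing equations, and in Section~\ref{expl} we integrate them. Section~\ref{special} treats positive curvature, rational weights and examples. Section~\ref{det} is devoted to determinants of Laplacians. The volume form is computed in Appendix~\ref{app}.

\subsection{Preliminaries and main results}\label{main}

Let $n\ge0$, $m=n+3$, $[m]=\{1,\dots,m\}$, and
\[
\Pi_m=\{\mu\in(0,1)^m:\ \mu_1+\dots+\mu_m=2\}.
\]
For $I\subset[m]$ put $\mu_I=\sum_{i\in I}\mu_i$, and write $\mu_{ij}=\mu_i+\mu_j$. We use the same notation for other vectors. A set $I$, possibly empty, is \emph{light} if $\mu_I<1$. The \emph{walls} $\mu_I=1$ cut $\Pi_m$ into convex \emph{chambers}, whose points are called \emph{generic}. By $\mu^{ij}$ we denote the $m-1$ weights obtained on replacing $\mu_i,\mu_j$ by their sum.

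For generic $\mu$ let $Q=Q_\mu$ be the quotient by $PGL_2$ of the set of $(x_1,\dots,x_m)\in(\PP^1)^m$ in which only light sets of points coincide. It is smooth and projective over $\Z$, of relative dimension $n$, and depends only on the chamber; see \cite[Sec.~8]{Ha}. For $a\in\R^m$ the bundle $\OO(a_1,\dots,a_m)$ descends to an $\R$-line bundle $L_a$ on $Q$, and $L_\mu$ is ample.

Lift $x_i$ to vectors $X_i$ and put $[ij]=\det(X_i,X_j)$. This is a section of $L_{e_i+e_j}$. Its divisor $D_{ij}$ is $Q_{\mu^{ij}}$ if $\mu_{ij}<1$, and is empty otherwise.

A metric on $L_a$ is given by a \emph{potential}: an $SL_2$-invariant function $u(X)$ that increases by $a_i\log|t|^2$ when $X_i$ is multiplied by $t$. The norm of a section is $\|\sigma\|^2=|\sigma|^2e^{-u}$. We equip $L_\mu$ with the potential
\begin{equation}\label{A}
\psi_\mu=-\log A_\mu,\qquad A_\mu(X)=\frac1\pi\int_\C\prod_{i=1}^m\bigl|\det\bigl((z,1),X_i\bigr)\bigr|^{-2\mu_i}\,d^2z .
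\end{equation}
Thus $\pi A_\mu$ is the area of a flat sphere with cone angles $2\pi(1-\mu_i)$.

The potential $\psi_\mu$ is continuous. On the set $M_{0,m}$ of distinct points, $\omega_\mu=\frac i{2\pi}\partial\bar\partial\psi_\mu$ is the complex hyperbolic K\"ahler form \cite{DM,Th}. Hence $\psi_\mu$ is plurisubharmonic everywhere. If $(1-\mu_{ij})^{-1}\in\Z$ for all light pairs, then $Q(\C)$ is the quotient of the ball by a lattice \cite{DM}.

Denote the metrized bundle by $\bar L_\mu$. The \emph{volume} and the \emph{height} are
\[
V(\mu)=\int_{Q(\C)}\omega_\mu^n,\qquad H(\mu)=2\,\widehat{\deg}\ \hat c_1(\bar L_\mu)^{n+1}.
\]
We set $V(\mu^{ij})=H(\mu^{ij})=0$ if $\mu_{ij}\ge1$. We also write
\[
\gamma(a)=\frac{\Gamma(a)}{\Gamma(1-a)},\qquad \ell(a)=\log|\gamma(a)|,\qquad h_p=1+\frac12+\dots+\frac1p,\quad h_0=0 .
\]

\begin{theorem}[Governing equations]\label{T1}
Let $n\ge1$, let $\mu$ be generic, and let $\eta\in\R^m$ satisfy $\sum\eta_i=0$. Then
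\begin{equation}\label{GE}
\partial_\eta H=\sum_{i<j}\eta_{ij}H(\mu^{ij})+\partial_\eta V+V\sum_{i}\eta_i\,\ell'(\mu_i).
\end{equation}
\end{theorem}

For a light set $I$ and $0\le p\le n$ define
\begin{equation}\label{c}
c_p(I)=\sum_{\substack{S\subset[m]\setminus I\\ S\text{ light}}}(-1)^{|I|+|S|}\binom{m-1-|I|-|S|}{p+1-|I|}(1-\mu_S)^{n-p}.
\end{equation}
A binomial coefficient with negative lower index is zero. Let $\zeta(s,a)$ be the Hurwitz zeta function, with the convention $\zeta(s,0)=\zeta(s,1)$. For $1\le p\le n$ put
\begin{equation}\label{xi}
\xi_p(s)=\frac12\sum_{I\text{ light}}c_p(I)\Bigl(\zeta(s,1-\mu_I)-(-1)^p\zeta(s,\mu_I)\Bigr).
\end{equation}

\begin{theorem}[Explicit closed formula for the height]\label{T2}
For generic $\mu$ we have $\xi_p(-p)=V(\mu)$ for $1\le p\le n$, and
\begin{equation}\label{MAIN}
\frac{H(\mu)}{V(\mu)}=\sum_{i=1}^m\log\frac{\Gamma(\mu_i)}{\Gamma(1-\mu_i)}-\sum_{p=1}^n\left(2\,\frac{\xi_p'(-p)}{\xi_p(-p)}+h_p\right).
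\end{equation}
The function $H$ extends continuously to $\Pi_m$.
\end{theorem}

On a wall the complex hyperbolic metric has cusps, and we define the height there by continuity. It is given by \eqref{MAIN} with the light sets of any adjacent chamber. For $n\ge2$ it is also given by the convergent integral formula \eqref{rec} below.

Put $D=\sum\mu_{ij}D_{ij}$. Then $K_Q+D\cong L_{(n+1)\mu}$, and $(n+1)\psi_\mu$ is a K\"ahler--Einstein potential. Add a constant so that the associated measure has mass one. The \emph{canonical height} \cite{AB} of the pair is then
\[
\hat h=\frac{\widehat{\deg}\ \hat c_1(\overline{K_Q+D})^{n+1}}{(n+1)(K_Q+D)^n}.
\]

\begin{corollary}[Canonical height]\label{C1}
For generic $\mu$,
\[
\hat h=-\frac12\log\frac{\pi^nV(\mu)}{n!}-\sum_{p=1}^n\left(\frac{\xi_p'(-p)}{\xi_p(-p)}+\frac{h_p}2\right).
\]
\end{corollary}

Theorem~\ref{T3} extends this to positive curvature. For rational weights $\xi_p$ is a combination of Dirichlet $L$-functions. Under the Deligne--Mostow condition for arithmeticity, all characters of the right parity enter equally, as the conjecture of \cite{MR1} predicts. Here $\{\cdot\}$ is the fractional part and $\varphi$ is Euler's function.

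\begin{corollary}[Arithmetic weights]\label{C2}
Let the $\mu_i$ have least common denominator $d\ge3$. Suppose that $\sum_i\{t\mu_i\}$ equals $1$ or $m-1$ for every $t\in(\Z/d)^*$ other than $\pm1$. Then, modulo rational multiples of $\log q$ for primes $q\mid d$,
\[
\frac{\xi_p'(-p)}{\xi_p(-p)}\equiv\frac2{\varphi(d)}\sum_{\chi(-1)=(-1)^{p+1}}\frac{L'(-p,\chi)}{L(-p,\chi)},
\]
where $\chi$ runs over the primitive characters of conductor dividing $d$.
\end{corollary}

\section{Governing equations}\label{gov}

We often use the fact that a difference operator of order $|U|$ kills polynomials of lower degree:
\begin{equation}\label{fd}
\sum_{S\subset U}(-1)^{|S|}P(S)=0
\end{equation}
whenever $P$ is a polynomial of degree less than $|U|$ in the indicator variables of $S$.

\begin{lemma}[Volume]\label{vol}
For generic $\mu$ and each $i$,
\begin{equation}\label{V}
V=-\sum_{J\ni i,\ J\text{ light}}(-1)^{|J|}(1-\mu_J)^n=-\sum_{S\not\ni i,\ S\text{ light}}(-1)^{|S|}(1-\mu_S)^n .
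\end{equation}
If $n\geq1$ and $\sum\eta_i=0$, then
\begin{equation}\label{dV}
\partial_\eta V=\frac n{n+1}\sum_{i<j}\eta_{ij}V(\mu^{ij}).
\end{equation}
\end{lemma}

\begin{proof}
The number $V=L_\mu^n$ is a polynomial on each chamber, so we may take $\mu$ rational. For large divisible $k$ the sections of $L_{k\mu}$ are the $SL_2$-invariants in $\bigotimes\operatorname{Sym}^{k\mu_j}$. Their number is the coefficient of $t^{k(1-\mu_i)}$ in $(1-t)^{-n-1}\prod_{j\ne i}(1-t^{k\mu_j+1})$. The leading term in $k$ gives the first formula. The second follows from \eqref{fd} with $U=[m]\setminus\{i\}$, on passing from the non-light $S$ to their complements.

Since $\sum_{j\ne i}\eta_{ij}=(n+1)\eta_i$, we have
\begin{equation}\label{Leta}
(n+1)L_\eta=\sum_{i<j}\eta_{ij}L_{e_i+e_j}.
\end{equation}
Together with $\partial_\eta V=nL_\eta L_\mu^{n-1}$, this gives \eqref{dV}.
\end{proof}

Write $(\bar L_0\cdots\bar L_n)$ for twice the arithmetic intersection number. It is symmetric and multilinear on the real span of the ample bundles with continuous plurisubharmonic potentials, and this span contains all bundles with smooth potentials \cite{Zh,Mo}. Let $u_k$ be the potentials and $\omega_k$ their curvature currents. We use two standard rules; for continuous potentials see \cite{CLT}.
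\begin{itemize}
\item[(i)] Adding a function $f$ to $u_0$ adds $\int f\,\omega_1\cdots\omega_n$ to the intersection number.
\item[(ii)] If the divisor $E$ of a section $\sigma$ of $L_0$ is flat over $\Z$, then
\[
(\bar L_0\cdots\bar L_n)=(\bar L_1\cdots\bar L_n)|_E+\int(u_0-\log|\sigma|^2)\,\omega_1\cdots\omega_n .
\]
\end{itemize}
The restriction of $\bar L_\mu$ to $D_{ij}$ is $\bar L_{\mu^{ij}}$, as one sees by putting $X_i=X_j$ in \eqref{A}. So for any real numbers $a_{ij}=a_{ji}$ with $\sum_{j\ne i}a_{ij}=\mu_i$ we have
\begin{equation}\label{rec}
H(\mu)=\sum_{i<j}a_{ij}H(\mu^{ij})+\int_{M_{0,m}}\Bigl(\psi_\mu-\sum_{i<j}a_{ij}\log|[ij]|^2\Bigr)\omega_\mu^n .
\end{equation}
Here we used that $\omega_\mu^n$ does not charge divisors, its potential being continuous.

Take $X_m=(1,0)$ and $X_i=(x_i,1)$ for $i<m$, with $x_{n+1}=0$ and $x_{n+2}=1$. Proposition~\ref{PA} in the Appendix shows that in the coordinates $x_1,\dots,x_n$
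\begin{equation}\label{MA}
\omega_\mu^n=\rho_\mu\,d^{2n}x,\qquad
\rho_\mu=\frac{n!}{\pi^n}\,A_\mu^{-n-1}\prod_{i=1}^m\gamma(\mu_i)^{-1}\prod_{i<j}|[ij]|^{-2\mu_{ij}} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let the subscript $t$ refer to the weights $\mu+t\eta$. Fix smooth potentials $w_{ij}$ on $L_{e_i+e_j}$. By \eqref{Leta}, $w=\frac1{n+1}\sum\eta_{ij}w_{ij}$ is a potential on $L_\eta$; let $\bar N=(L_\eta,w)$.

Locally on $Q(\C)$ the integral \eqref{A} is holomorphic and uniformly bounded for complex weights near $\mu$. Hence $f_t=(\psi_t-\psi_0)/t-w$ converges uniformly to $\dot\psi-w$, where $\dot\psi=\partial_\eta\psi_\mu$.

The bundle $\bar L_t$ is $\bar L_0+t\bar N$ with $tf_t$ added to the potential. All mixed curvature measures of $\bar N,\bar L_0,\bar L_t$ have bounded total variation. So by (i) the intersection numbers of these three bundles stay bounded, and change by $O(t)$ when a factor $\bar L_t$ is replaced by $\bar L_0$. Also $\omega_t^k\omega_0^{n-k}\to\omega_0^n$ weakly, by the Bedford--Taylor continuity theorem. Therefore
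\[
\frac{H_t-H_0}t=\sum_{k=0}^n\Bigl((\bar N\bar L_t^k\bar L_0^{n-k})+\int f_t\,\omega_t^k\omega_0^{n-k}\Bigr)
\longrightarrow(n+1)\Bigl((\bar N\bar L_0^n)+\int(\dot\psi-w)\,\omega_0^n\Bigr).
\]
Applying (ii) to the sections $[ij]$, we obtain
\begin{equation}\label{dH}
\partial_\eta H=\sum_{i<j}\eta_{ij}H(\mu^{ij})+\int\Bigl((n+1)\dot\psi-\sum_{i<j}\eta_{ij}\log|[ij]|^2\Bigr)\omega_\mu^n .
\end{equation}

By \eqref{MA} the last integrand equals $\partial_\eta\log\rho_\mu+\sum\eta_i\ell'(\mu_i)$. It remains to check that $\int\partial_\eta\rho_\mu=\partial_\eta V$. Put $G=\sum\eta_{ij}(w_{ij}-\log|[ij]|^2)$. For $|t|\le t_0$ we have $\rho_t\asymp\rho_0e^{tG}$ and $|\partial_t\rho_t|\le C(1+|G|)\rho_t$. Since $\rho_{\pm t_0}$ are integrable, $\partial_t\rho_t$ has an integrable majorant for $|t|\le t_0/2$. So we may differentiate $V=\int\rho$ under the integral sign.
\end{proof}

\section{Height: explicit expression}\label{expl}
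\subsection{A solution of the governing equations}

For $0<a<1$ put
\[
Z_p(a)=\zeta'(-p,a)+h_p\,\zeta(-p,a),\qquad E_p(a)=(-1)^pZ_p(a)-Z_p(1-a),
\]
where the prime on $\zeta$ is the derivative in $s$. Lerch's formula gives $E_0=\ell$. From $\partial_a\zeta(s,a)=-s\zeta(s+1,a)$ we get $dZ_p/da=pZ_{p-1}$. Thus
\begin{equation}\label{E}
\frac{dE_p}{da}=-pE_{p-1}\quad(p\ge1),\qquad E_p(1-a)=(-1)^{p+1}E_p(a).
\end{equation}
For $p\ge1$ the function $Z_p$ is continuous on $[0,1]$ and $Z_p(0)=Z_p(1)$. In particular $E_p(1)=0$ for even $p\ge2$.

Set $E_0(0)=0$ and define
\begin{equation}\label{Phi}
\Phi(\mu)=\sum_{p=0}^n\ \sum_{I\text{ light}}c_p(I)E_p(\mu_I).
\end{equation}
By \eqref{V} we have $c_0(\{i\})=V$, while $c_0(I)=0$ for $|I|\ge2$. So the terms with $p=0$ add up to $V\sum\ell(\mu_i)$.

\begin{lemma}\label{LPhi}
If $n\ge1$, $\mu$ is generic and $\sum\eta_i=0$, then
\[
\partial_\eta\Phi=\sum_{i<j,\ \mu_{ij}<1}\eta_{ij}\Phi(\mu^{ij})+V\sum_i\eta_i\,\ell'(\mu_i).
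\]
\end{lemma}

\begin{proof}
Write $\Phi$ as a sum over the decompositions $[m]=I\sqcup S\sqcup R$ with $I$ and $S$ light. If the blocks have sizes $a,b,c$, then $c\ge1$ and the summand is $T_{a,b,c}(\mu_I,\mu_S)$, where
\[
T_{a,b,c}(u,t)=(-1)^{a+b}\sum_{p=0}^{n}\binom{c-1}{p+1-a}(1-t)^{n-p}E_p(u),\qquad n=a+b+c-3 .
\]
For $a\ge1$ and for $b\ge1$, respectively, we claim that
\begin{align*}
\partial_uT_{a,b,c}&=(a-1)T_{a-1,b,c}-(c-1)T_{a,b,c-1}-\delta_{a,1}(-1)^b(1-t)^n\ell'(u),\\
\partial_tT_{a,b,c}&=(b-1)T_{a,b-1,c}-(c-1)T_{a,b,c-1}.
\end{align*}
The term with $\ell'$ comes from $p=0$. For the rest, use \eqref{E} and compare the coefficients of $(1-t)^{n-1-p}E_p(u)$. With $j=p+1-a$, the two claims become the identities
\begin{align*}
(p+1)\tbinom{c-1}{j+1}&=(a-1)\tbinom{c-1}{j+1}+(c-1)\tbinom{c-2}{j},\\
(n-p)\tbinom{c-1}{j}&=(b-1)\tbinom{c-1}{j}+(c-1)\tbinom{c-2}{j}.
\end{align*}

For each block $B$ we have $\sum_{i<j\in B}\eta_{ij}=(|B|-1)\eta_B$, and $\eta_R=-\eta_I-\eta_S$. Hence, apart from the term with $\ell'$, the derivative of a summand is $\sum\eta_{ij}T^{ij}$. Here $i<j$ runs over the pairs lying in one block, and $T^{ij}$ is the summand with $i$ and $j$ merged. Summing over all decompositions gives $\sum_{i<j}\eta_{ij}\Phi(\mu^{ij})$, where $\Phi(\mu^{ij})$ is defined by \eqref{c} and \eqref{Phi} even if $\mu_{ij}>1$. By \eqref{V} the terms with $\ell'$ add up to $V\sum\eta_i\ell'(\mu_i)$.

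It remains to show that all the $c_p(I)$ vanish when one weight, say the last, exceeds $1$. In that case $S$ in \eqref{c} runs over all subsets of $U=[m-1]\setminus I$. The summand is zero or a polynomial of degree at most $(p+1-|I|)+(n-p)=|U|-1$, so \eqref{fd} applies.
\end{proof}

We need the coefficients in two situations. Suppose first that $J\ne\emptyset$ is light and that the light subsets of $J^c$ are exactly its proper subsets. By \eqref{fd}, the sum \eqref{c} is minus the missing term $S=J^c$, in which $\binom{-1}j=(-1)^j$. This gives
\begin{equation}\label{cJ}
c_p(J)=-(-1)^{|J|}(1-\mu_J)^{n-p}\ \text{ if }|J|\le p+1,\qquad c_p(J)=0\ \text{ otherwise}.
\end{equation}

Next consider the \emph{projective chamber}, where $\mu_{im}>1$ for all $i<m$, and put $v=1-\mu_m$. The light sets are $\{m\}$ and the proper subsets of $[m-1]$, and $V=v^n$. If $m\notin I$, the terms of \eqref{c} with $m\notin S$ cancel by \eqref{fd}; for $I=\emptyset$ the missing term $S=[m-1]$ is zero. Only $S=\{m\}$ is left. Together with \eqref{cJ} this gives
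\begin{equation}\label{cP}
c_p(\{m\})=v^{n-p},\qquad c_p(I)=-(-1)^{|I|}\binom{n+1-|I|}{n-p}v^{n-p}\quad(I\subsetneq[m-1]).
\end{equation}
The \emph{flat limit} is the limit in which $\mu_m\to1$ and the other weights tend to positive numbers. Weights close to such a limit lie in the projective chamber.

\begin{lemma}\label{LPhi2}
For $n\ge1$ the function $\Phi$ extends continuously to $\Pi_m$ and tends to zero in the flat limit.
\end{lemma}

\begin{proof}
On each chamber $\Phi$ extends continuously to the closure in $\Pi_m$. So it suffices to compare the two limits at a point lying on a single wall $\mu_J=1$. There $2\le|J|\le n+1$. The terms present only on the side $\mu_J<1$ are those with $S=J$ or $I=J$.

A term with $S=J$ tends to zero if $p<n$, and its binomial coefficient vanishes if $p=n$. By \eqref{cJ} the terms with $I=J$ tend to $-(-1)^{|J|}E_n(1)$. On the other side we get $-(-1)^{m-|J|}E_n(1)$. These limits agree, because either $m$ is even or $E_n(1)=0$.

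In the flat limit $v^n\ell(\mu_m)\to0$, and \eqref{cP} shows that
\[
\Phi\to E_n(1)-\sum_{I\subsetneq[m-1]}(-1)^{|I|}E_n(\mu_I),\qquad\text{where now }\mu_{[m-1]}=1 .
\]
By \eqref{E}, the sum over all $I\subset[m-1]$ changes sign under complementation, so it vanishes. The limit is therefore $(1+(-1)^n)E_n(1)=0$.
\end{proof}

\begin{lemma}\label{LB}
Let $\mu$ be generic, $1\le p\le n$, and $f=(-1)^pB_{p+1}/(p+1)$, where $B_{p+1}$ is the Bernoulli polynomial. Then $\sum_Ic_p(I)f(\mu_I)=V$. If $\nu\in\R^m$ and $\sum\nu_i=1$, then $\sum_Ic_p(I)f(\nu_I)=0$.
\end{lemma}

\begin{proof}
For arbitrary $\nu\in\R^m$ put $F(J)=f(\nu_J)+(-1)^pf(\nu_{J^c})$. We claim that
\begin{equation}\label{BF}
\sum_{I\text{ light}}c_p(I)f(\nu_I)=-\sum_{J\ni m,\ J\text{ light}}(-1)^{|J|}(1-\mu_J)^{n-p}F(J).
\end{equation}
In the projective chamber this follows from \eqref{cP} and \eqref{fd}, since $\deg f=p+1$.

On each chamber both sides are polynomials in $\mu$. We compare their jumps across a wall $\mu_J=1$ with $m\in J$. Put $\epsilon=1-\mu_J$, $k=|J|$ and $k'=m-k$. On the left, the terms with $I=J$ are given by \eqref{cJ}. The terms with $S=J$ add up to
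\[
(-1)^k\epsilon^{n-p}\sum_{I\subsetneq J^c}(-1)^{|I|}\binom{k'-1-|I|}{k'-2-p}f(\nu_I).
\]
This is zero if $k'\le p+1$. Otherwise it equals $-(-1)^{k+p}\epsilon^{n-p}f(\nu_{J^c})$, by \eqref{fd}. So the terms present only for $\epsilon>0$ add up to
\[
-(-1)^k\epsilon^{n-p}\bigl(f(\nu_J)\mathbf 1_{k\le p+1}+(-1)^pf(\nu_{J^c})\mathbf 1_{k'>p+1}\bigr).
\]
By symmetry, those present only for $\epsilon<0$ add up to
\[
(-1)^k\epsilon^{n-p}\bigl(f(\nu_J)\mathbf 1_{k>p+1}+(-1)^pf(\nu_{J^c})\mathbf 1_{k'\le p+1}\bigr).
\]
The difference is $-(-1)^k\epsilon^{n-p}F(J)$, which is the jump of the right side. This proves \eqref{BF}.

If $\sum\nu_i=1$, then $F=0$ by the reflection formula for $B_{p+1}$. If $\nu=\mu$, then
\[
F(J)=\frac{B_{p+1}(1+\epsilon)-B_{p+1}(\epsilon)}{p+1}=\epsilon^p,
\]
and we conclude by \eqref{V}.
\end{proof}

\subsection{The constant of integration}

\begin{lemma}\label{Lflat}
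For $n\ge1$ the height $H$ tends to zero in the flat limit.
\end{lemma}

\begin{proof}
In the projective chamber put $x_m=\infty$. Then $Q$ is the projective space of the tuples $(x_1,\dots,x_{m-1})$ modulo translations, and $L_\mu=v\,\OO(1)$.

On the sphere $\sum x_i=0$, $\sum|x_i|^2=1$ the part $|z|\le2$ of the integral \eqref{A} stays bounded. Indeed, the total weight of every proper subset of $[m-1]$ stays away from $1$. The part $|z|>2$ is $1/v+O(1)$. So $\psi_\mu=v\psi_{FS}+\log v+O(v)$, where $\psi_{FS}$ is a Fubini--Study potential. By (i),
\[
H=(n+1)v^n\log v+O(v^{n+1}).\qedhere
\]
\end{proof}

\begin{lemma}\label{Lwall}
Let $n\ge2$ and $a_{ij}=\frac{\mu_{ij}}{n+1}-\frac2{(n+1)(n+2)}$, so that $\sum_{j\neq i}a_{ij}=\mu_i$. Then the integral in \eqref{rec} converges and is continuous on the whole of $\Pi_m$.
\end{lemma}

\begin{proof}
We find an integrable majorant for all $\mu$ near a given $\mu^0\in\Pi_m$. Put $x_m=\infty$. Group the other points into clusters by repeatedly joining the two closest clusters. This produces $n+1$ clusters $I$ with $|I|\ge2$. Let $y_I=x_i-x_j$ be the difference that realizes the distance at which $I$ is formed. There are finitely many combinatorial types, and we consider one of them.

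Normalize $y_{[m-1]}=1$. The numbers $y_I$ of the $n$ proper clusters are then coordinates, and $d^{2n}x=\prod d^2y_I$. Let $I^+$ be the next cluster containing $I$, and put $t_I=\log|y_{I^+}/y_I|\ge0$. If $I$ is the smallest cluster containing $k$ and $l$, then $|y_I|\le|x_k-x_l|\le m|y_I|$. A cluster $I$ contains $|I|-1$ clusters, itself included, and $\sum_{k<l\in I}\mu_{kl}=(|I|-1)\mu_I$. So \eqref{MA} gives
\begin{equation}\label{sec}
\omega_\mu^n\le CA_\mu^{-n-1}\exp\Bigl(-2\sum_I(|I|-1)(1-\mu_I)t_I\Bigr)\prod_I dt_I\,d\arg y_I ,
\end{equation}
where $I$ runs over the proper clusters.

The clusters with $\mu^0_I\ge1$ form a chain. Let $J$ be the smallest of them. For every cluster $I\ne J$ and all $\mu$ near $\mu^0$, the number $1-\mu_I$ has a fixed sign and stays away from zero. If $J=[m-1]$, then $A_\mu\ge c>0$, and \eqref{sec} decays exponentially in all the $t_I$.

Suppose that $J$ is proper. Fix $k\in J$ and restrict the integral \eqref{A} to the annulus $e^{-1}|y_J|\le|z-x_k|\le|y_{J^+}|$. There $|z-x_l|\le C|z-x_k|$ for $l\in J$, and $|z-x_l|\le C|x_k-x_l|$ for $l\notin J$. Hence
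\[
A_\mu\ge c\,\exp\Bigl(2\sum_{I\supsetneq J}(\mu_I-1)t_I\Bigr)\int_0^{1+t_J}e^{2(\mu_J-1)\tau}\,d\tau .
\]
With $\epsilon=|1-\mu_J|$, the last integral is at least
\[
e^{2\max(\mu_J-1,0)\,t_J}\,\frac{1+t_J}{1+2\epsilon(1+t_J)} .
\]
Insert this in \eqref{sec}. Every proper cluster has $1\le|I|-1\le n$, and $e^{-2\epsilon t}(1+2\epsilon(1+t))^{n+1}$ is bounded. So the density is at most
\[
C(1+t_J)^{-n-1}\exp\Bigl(-\delta\sum_{I\ne J}t_I\Bigr),
\]
with $\delta>0$ independent of $\mu$.

Finally, the points form a set of bounded diameter and their mutual distances are at least $e^{-\sum t_I}$. So $\psi_\mu$ and all $\log|[ij]|$ are $O(1+\sum t_I)$. Since $n\ge2$, dominated convergence applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $g_n=h_1+\dots+h_n$, so that $g_0=0$ and $g_n=\frac{n+1}ng_{n-1}+1$. We show by induction on $n$ that
\begin{equation}\label{HP}
H=g_nV+\Phi .
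\end{equation}
For $n=0$, the beta integral \eqref{beta} gives $H=-\log A_\mu(0,1,\infty)=\sum\ell(\mu_i)=\Phi$.

Let $n\ge1$. By Theorem~\ref{T1}, Lemma~\ref{LPhi}, \eqref{dV} and the induction hypothesis, $H-g_nV-\Phi$ is constant on each chamber. By Lemmas~\ref{LPhi2} and~\ref{Lflat} this constant is zero in the projective chamber, and hence in its images under permutations of the weights.

Suppose that $n\ge2$. By the induction hypothesis and Lemma~\ref{LPhi2}, each function $H(\mu^{ij})$ extends continuously to $\Pi_m$, including the wall $\mu_{ij}=1$. By \eqref{rec} and Lemma~\ref{Lwall}, so does $H$. As $V$ and $\Phi$ are continuous too, the constant is the same in all chambers.

Suppose that $n=1$. Then \eqref{c} gives
\begin{equation}\label{n1}
\Phi=V\sum_i\ell(\mu_i)+\sum_iE_1(\mu_i)-\sum_{i<j,\ \mu_{ij}<1}E_1(\mu_{ij})-E_1(0).
\end{equation}
Up to permutation there is only one more chamber, namely $\mu_{14},\mu_{24},\mu_{34}<1$. In it $x_1,x_2,x_3$ are distinct, $Q=\PP^1$, $L_\mu=\mu_4\OO(1)$ and $V=\mu_4$. Let $\mu_4\to0$, while the other weights tend to a point of $\Pi_3$. Then $\Phi\to0$ by \eqref{n1}. Also $\psi_\mu=\mu_4\psi_{FS}+O(1)$, so $H\to0$ by (i). The constant again vanishes.

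This proves \eqref{HP} and the continuity of $H$. Since $\zeta(-p,a)=-B_{p+1}(a)/(p+1)$, Lemma~\ref{LB} says that $\xi_p(-p)=V$. Hence
\[
\Phi=V\sum_i\ell(\mu_i)-2\sum_{p=1}^n\bigl(\xi_p'(-p)+h_pV\bigr),
\]
and \eqref{HP} becomes \eqref{MAIN}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
The canonical bundle of $(\PP^1)^m$ descends to $K_Q=L_{(-2,\dots,-2)}$. Under the normalization used in \eqref{MA}, its generator over $\Z$ is $\pm\,dx_1\wedge\dots\wedge dx_n$. Moreover $\sum_{j\ne i}\mu_{ij}-2=(n+1)\mu_i$, and $[ij]$ is a trivialization when $\mu_{ij}>1$. So $K_Q+D\cong L_{(n+1)\mu}$.

A potential $u$ on this bundle defines the measure $e^u\prod|[ij]|^{-2\mu_{ij}}d^{2n}x$. By \eqref{MA}, the measure of $u=(n+1)\psi_\mu+C$ has mass one when
\[
C=-\log\frac{\pi^nV}{n!}-\sum_i\ell(\mu_i).
\]
By (i), $\hat h=\frac12(H/V+C)$. Now apply \eqref{MAIN}.
\end{proof}

\section{Height for spherical metrics and rational weights}\label{special}
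\subsection{Spherical metrics}

Let $\mu_1,\dots,\mu_{m-1}>0$ have sum $1+v$ with $v<0$, and put $\mu_m=1-v$. On the space $\PP^n$ of Lemma~\ref{Lflat} consider $D=\sum_{i<j<m}\mu_{ij}D_{ij}$. Now $-(K+D)$ is ample, and the pair carries a cone metric of constant positive holomorphic curvature \cite{CHL}. We define $\hat h$ as before, with $-(K+D)$ in place of $K+D$. We define $\xi_p$ by \eqref{xi} with the sets and coefficients \eqref{cP}, reading $\zeta(s,v)$ as $\zeta(s,1+v)+(-1)^p|v|^{-s}$.

\begin{theorem}[Log Fano pairs]\label{T3}
With this notation, $\xi_p(-p)=v^n$ and
\[
\hat h=\frac12\log\frac{\pi^n|v|^n}{n!}+\sum_{p=1}^n\left(\frac{\xi_p'(-p)}{\xi_p(-p)}+\frac{h_p}2\right).
\]
\end{theorem}

\begin{proof}
Consider all positive $\mu_1,\dots,\mu_{m-1}$ whose proper partial sums are less than $1$, and for $v\ne0$ put
\[
A=\lim_{R\to\infty}\Bigl(\frac1\pi\int_{|z|<R}\prod_{i<m}|z-x_i|^{-2\mu_i}\,d^2z+\frac{R^{-2v}}v\Bigr).
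\]
Expanding the integrand at infinity shows that $vA$ is analytic in the weights and equals $1$ at $v=0$. For $v>0$ this $A$ is the integral \eqref{A}. So translation invariance, homogeneity and the identity \eqref{bord} persist for $v<0$.

By the inequality of arithmetic and geometric means,
\[
\prod_{i<m}|z-x_i|^{-2\mu_i}\le\sum_{i<m}\frac{\mu_i}{1+v}\,|z-x_i|^{-2-2v}.
\]
For $v<0$ the regularized integral of the right side is zero. Hence $A<0$, unless all the points coincide.

Thus $\phi=-v^{-1}\log(vA)$ is a continuous potential on $\OO(1)$, analytic in the weights. By \eqref{bord}, the determinant of its complex Hessian on $M_{0,m}$ is
\[
\frac{\Gamma(1+v)}{\Gamma(1-v)}\,(vA)^{-n-1}\prod_{i<m}\gamma(\mu_i)^{-1}\prod_{i<j<m}|x_i-x_j|^{-2\mu_{ij}}>0 .
\]
The Hessian is positive for $v>0$, and therefore for all $v$. So $\phi$ is a plurisubharmonic K\"ahler--Einstein potential.

For $v<0$ equip $v\,\OO(1)$ with the potential $\psi=-\log|A|=v\phi+\log|v|$. Let $H$ be its height and $V=v^n$. Formula \eqref{MA} holds, and the proof of Theorem~\ref{T1} applies, the dual bundle now being the positive one.

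Extend $Z_p$ to $(-1,0)$ by $Z_p(a)=Z_p(1+a)+a^p(h_p-\log|a|)$. This keeps $E_0=\ell$ and $dE_p/da=-pE_{p-1}$ valid on $(1,2)$. Lemma~\ref{LPhi} uses only these relations and the family of light sets, which we keep as in the projective chamber. Both $H$ and $\Phi$ tend to zero as $v\to0^-$, by the computations in Lemmas~\ref{LPhi2} and~\ref{Lflat}. For $n=0$ the beta integral continues analytically. So \eqref{HP} follows by the same induction.

The equality $\xi_p(-p)=v^n$ is a polynomial identity, already proved for $v>0$. As in the proof of Corollary~\ref{C1}, we get $\hat h=-\frac12(H/V+C)$ with $C=-\log(\pi^n|v|^n/n!)-\sum\ell(\mu_i)$. The formula follows.
\end{proof}

When $\mu_1,\dots,\mu_{m-1}\to0$, all the $\xi_p'(-p)$ tend to zero by \eqref{cP} and \eqref{fd}. We recover the value $\frac12\log(\pi^n/n!)+\frac12\sum h_p$, which corresponds to the Fubini--Study height of $\PP^n$ found in \cite{GS}. For $n=1$, the combination of Hurwitz zeta functions in \eqref{n1} is the one found in \cite{K,AB}, the orders of the three conical singularities being $-\mu_{12},-\mu_{13},-\mu_{23}$.

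\subsection{Rational weights}

\begin{proof}[Proof of Corollary~\ref{C2}]
If $\mu$ is on a wall, we use the light sets of an adjacent chamber; Lemma~\ref{LB} holds on its closure. For $t\in(\Z/d)^*$ let $\xi_{p,t}$ be obtained from \eqref{xi} by replacing $\mu_I$ with $\{t\mu_I\}$ inside the zeta functions. Then $\xi_{p,-t}=(-1)^{p+1}\xi_{p,t}$ and $\xi_{p,1}(-p)=V$.

If the numbers $\nu_i=\{t\mu_i\}$ have sum $1$, then $\{t\mu_I\}=\nu_I$ for all proper $I$. So $\xi_{p,t}(-p)=0$ by Lemma~\ref{LB}. If their sum is $m-1$, we apply this to $-t$. Thus $\xi_{p,t}(-p)=0$ for all $t\ne\pm1$.

Write $\xi_p=\sum_\chi\xi_{p,\chi}$, where $\xi_{p,\chi}=\varphi(d)^{-1}\sum_t\chi(t)\xi_{p,t}$. Only characters with $\chi(-1)=(-1)^{p+1}$ occur, and each of them has $\xi_{p,\chi}(-p)=2V/\varphi(d)$. Moreover $\xi_{p,\chi}(s)=P_\chi(s)L(s,\chi)$. Here $P_\chi$ is a finite combination, with algebraic coefficients, of powers $r^s$ of rational numbers composed of primes dividing $d$. Hence
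\[
\xi_p'(-p)=\frac{2V}{\varphi(d)}\sum_\chi\frac{L'(-p,\chi)}{L(-p,\chi)}+\sum_\chi P_\chi'(-p)L(-p,\chi).
\]
In the last sum the coefficient of each $\log q$ is Galois invariant, and so it is rational.
\end{proof}

\subsection{Two ball quotient surfaces}

Let $n=2$, and suppose that all $\mu_{ij}\le1$. With $\Theta(a)=(1-a)E_1(a)+E_2(a)$, formula \eqref{HP} reads
\[
H=V\Bigl(\frac52+\sum_i\ell(\mu_i)\Bigr)+\sum_i\Theta(\mu_i)-\sum_{i<j}\Theta(\mu_{ij})-\Theta(0).
\]
Write $\Lambda_p(\chi)=L'(-p,\chi)/L(-p,\chi)$. Let $\chi_d$ be the real primitive character of conductor $d$, so that $L(s,\chi_1)=\zeta(s)$.

The weights $(1,1,1,1,2)/3$ give a Picard modular surface. Here $V=1/9$ and
\[
\frac HV=\Lambda_0(\chi_3)-2\Lambda_1(\chi_1)-2\Lambda_2(\chi_3)-\frac52-\frac34\log3 .
\]
This has the shape of the formulae of Bruinier and Howard \cite{BH}, which concern other integral models.

The weights $(4,4,5,5,6)/12$ give a compact non-arithmetic ball quotient \cite{DM}. Here $V=13/72$ and
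\begin{align*}
\xi_1(s)&=\tfrac14(3^s-3)\bigl(2+(2^s-1)^2\bigr)\zeta(s)-\tfrac13\,12^sL(s,\chi_{12}),\\
\xi_2(s)&=-\bigl(3\cdot3^s+\tfrac32\,6^s\bigr)L(s,\chi_3)-\bigl(3\cdot4^s+12^s\bigr)L(s,\chi_4).
\end{align*}
Therefore
\begin{multline*}
\frac HV=\Lambda_0(\chi_4)-\frac{18\Lambda_1(\chi_1)+8\Lambda_1(\chi_{12})}{13}-\frac{12\Lambda_2(\chi_3)+14\Lambda_2(\chi_4)}{13}\\
-\frac52-\frac{85}{39}\log2-\frac{47}{52}\log3 .
\end{multline*}
In contrast with Corollary~\ref{C2}, the characters enter with unequal coefficients.

\section{Mean value of the determinant of Laplacian}\label{det}

A point of $M_{0,m}$ defines a flat sphere of unit area with cone angles $2\pi(1-\mu_i)$, that is, the surface of a convex polyhedron. Let $\Delta$ be its Friedrichs Laplacian. Put
\[
\kappa=2+\sum_i\frac{\mu_i}{1-\mu_i},\qquad b_{ij}=\frac{\mu_i\mu_j}{1-\mu_i}+\frac{\mu_i\mu_j}{1-\mu_j}.
\]
Take all the $x_i$ finite and $X_i=(x_i,1)$. The formula of Aurell and Salomonson, proved in \cite[Sec.~3.2]{KJ}, states after rescaling to unit area that
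\begin{equation}\label{AS}
\log\det\Delta=\frac\kappa{12}\log(\pi A_\mu)+\frac1{12}\sum_{i<j}b_{ij}\log|x_i-x_j|^2-\sum_i\mathcal C(-\mu_i)+\mathbf C ;
\end{equation}
compare \cite[Prop.~2.1]{K}. Here $\mathbf C=\frac16-\frac43\log2-4\zeta'(-1)-\log\pi$ and, with the Barnes double zeta function $\zeta_B$,
\[
\mathcal C(\beta)=2\zeta_B'(0;\beta+1,1,1)-2\zeta'(-1)-\frac{\beta^2\log2}{6(\beta+1)}-\frac\beta{12}+\frac12\log(\beta+1).
\]

\begin{corollary}[Mean log-determinant]
For generic $\mu$, the mean value of $\log\det\Delta$ with respect to the complex hyperbolic volume is
\[
\frac\kappa{12}\log\pi-\frac{\kappa H(\mu)-\sum_{i<j}b_{ij}H(\mu^{ij})}{12\,V(\mu)}-\sum_i\mathcal C(-\mu_i)+\mathbf C ,
\]
where the heights are given by \eqref{MAIN} and the volume by \eqref{V}.
\end{corollary}

\begin{proof}
We have $\sum_{j\ne i}b_{ij}=\kappa\mu_i$. Integrate \eqref{AS} against $\omega_\mu^n$ and use \eqref{rec} with $a_{ij}=b_{ij}/\kappa$.
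\end{proof}

\appendix
\section{Appendix: Explicit volume form}\label{app}

The computation below is the complex version of Anderson's change of variables \cite{An}, known in conformal field theory from \cite{BaF}. It starts from the classical integral
\begin{equation}\label{beta}
\frac1\pi\int_\C|u|^{2a-2}|1-u|^{2b-2}\,d^2u=\frac{\gamma(a)\gamma(b)}{\gamma(a+b)},\qquad a,b>0,\quad a+b<1 .
\end{equation}

\begin{proposition}\label{PA}
Formula \eqref{MA} holds on $M_{0,m}$ for all $\mu\in\Pi_m$.
\end{proposition}

\begin{proof}
Let $\partial_i=\partial/\partial x_i$ for $1\le i\le n$, and let $\partial_0$ be the identity operator. Taking a Schur complement gives
\[
\det(\partial_a\bar\partial_bA)_{a,b=0}^n=(-1)^nA^{n+1}\det(\partial_i\bar\partial_j\psi)_{i,j=1}^n .
\]
So we must prove that
\begin{equation}\label{bord}
\det(\partial_a\bar\partial_bA)_{a,b=0}^n=(-1)^n\prod_{i=1}^m\gamma(\mu_i)^{-1}\prod_{i<j<m}|x_i-x_j|^{-2\mu_{ij}} .
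\end{equation}

Both sides are analytic in the weights on the convex set where $\sum\mu_i=2$ and all $\mu_i<1$. For the left side, use a partition of unity in $z$ and translate $z$ near each $x_i$. We may therefore assume that $\mu_1,\dots,\mu_n<0$.

In that range we can differentiate under the integral sign. The matrix in \eqref{bord} becomes the Gram matrix of the functions $1$ and $\mu_i/(z-x_i)$, $i\le n$, for the measure $\pi^{-1}\prod_{i<m}|z-x_i|^{-2\mu_i}d^2z$.

Put $\nu_i=\mu_i+1$ for $i\le n$, and $\nu_i=\mu_i$ for $i=n+1,n+2$. Bring the functions to the common denominator $\prod_{i\le n}(z-x_i)$, pass to the basis $1,z,\dots,z^n$ for the numerators, and apply Andr\'eief's identity. The Gram determinant is $\prod_{i\le n}\mu_i^2\prod_{i<j\le n}|x_i-x_j|^2$ times
\[
\mathcal D=\frac1{(n+1)!\,\pi^{n+1}}\int_{\C^{n+1}}\prod_{a<b}|z_a-z_b|^2\prod_{a=0}^n\prod_{i<m}|z_a-x_i|^{-2\nu_i}\,d^2z_0\cdots d^2z_n .
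\]

This is the integral of $\pi^{-n-1}\prod_{i<m}|P(x_i)|^{-2\nu_i}$ over the coefficients of the monic polynomial $P=\prod_a(z-z_a)$. Write
\[
P=\sum_{i<m}u_i\prod_{j<m,\ j\ne i}(z-x_j),\qquad \sum_{i<m} u_i=1 .
\]
The complex Jacobian of the coefficients with respect to $u_1,\dots,u_{n+1}$ is $\pm\prod_{i<j<m}(x_i-x_j)$. Iterating \eqref{beta}, and noting that $\sum(1-\nu_i)=\mu_m$, we obtain
\[
\mathcal D=\prod_{i<j<m}|x_i-x_j|^{2(1-\nu_i-\nu_j)}\ \frac{\prod_{i<m}\gamma(1-\nu_i)}{\gamma(\mu_m)} .
\]
Finally $a^2\gamma(-a)=-1/\gamma(a)$, $\gamma(1-a)=1/\gamma(a)$ and $|x_{n+1}-x_{n+2}|=1$. This gives \eqref{bord}.
\end{proof}

\end{document}
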